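# Asymptotically stable breathers and multi-breathers for FPU chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Fermi-Pasta-Ulam chains whose anharmonic force is cubic and soft at small amplitude. We prove that a breather without internal modes or threshold resonances is asymptotically stable under all small perturbations of finite energy. Such breathers are shown to exist for convex polynomial potentials. For one such potential we also construct asymptotically stable multi-breathers with any number of bumps.

## 1. Introduction

The subject of this paper is the infinite Fermi-Pasta-Ulam (FPU) chain
$$\ddot q_j=\phi'(q_{j+1}-q_j)-\phi'(q_j-q_{j-1}),\qquad j\in\mathbb Z,\tag{1.1}$$
with a smooth potential $\phi(r)=\frac12r^2+\frac13\phi_3r^3+\frac14\phi_4r^4+O(r^5)$. We call $\phi$ *soft* if $\phi_3=0$ and $\phi_4<0$. This restricts $\phi$ only at the origin.

A breather is a solution that is periodic in time and localized in space. FPU breathers have been obtained by variational methods [6], center manifold reduction [7], continuation [16], and computer-assisted estimates [15]. In [15], Arioli and Koch also prove spectral stability for several breathers in chains with an on-site potential. But spectral stability does not decide whether a perturbed breather survives; see [13].

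Normal forms give nonlinear stability for long but finite times [3,12]. To our knowledge, the only result for all times in a translation-invariant chain of oscillators is that of Bambusi [11]. It concerns weakly coupled oscillators whose anharmonic potential vanishes to order eight, so that the radiation behaves like a linear wave. A cubic force in one dimension is not a small perturbation in this sense. Our aim is to prove stability for all times in the presence of such a force.

Set $w_{2j}=\dot q_j$ and $w_{2j+1}=r_j=q_{j+1}-q_j$. Then (1.1) becomes
$$\dot w=L\nabla H(w),\qquad (Lw)_n=w_{n+1}-w_{n-1},\qquad H(w)=\sum_j\bigl[\tfrac12w_{2j}^2+\phi(w_{2j+1})\bigr].$$
The energy space is $\ell^2(\mathbb Z)$, with norm $\|\cdot\|$. We write $\langle n\rangle=1+|n|$. By a family of breathers we mean a smooth map $(\theta,E)\mapsto b(\theta,E)$ into an exponentially weighted $\ell^2$ space, nonconstant and $2\pi$-periodic in $\theta$, such that $b(\omega(E)t,E)$ is a solution with energy $E$.

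Fix $E$, let $T=2\pi/\omega$, and let $\Phi$ be the time-$T$ map of the linearized flow. Its essential spectrum is $\{e^{i\lambda T}:|\lambda|\le2\}$, which is a proper arc if $\omega>4$. The vectors $\partial_\theta b$ and $\partial_Eb$ are generalized eigenvectors for the eigenvalue $1$.

**Definition 1.1.** *The breather is strictly stable if $\omega>4$ and the following hold.*

*(a) The only eigenvalue of $\Phi$ on $\ell^2$ is $1$, and its algebraic multiplicity is two.*

*(b) $\Phi$ has no eigenvector in $\ell^\infty$ for the endpoints $e^{\pm2iT}$ of the arc.*

**Theorem 1.2.** *Let $\phi$ be soft and let $b(\cdot,E_0)$ be strictly stable. If the $\ell^2$ distance $\varepsilon$ from $w(0)$ to this orbit is sufficiently small, then the solution exists for all $t\ge0$, and $w=b(\theta(t),E(t))+v(t)$ with*
$$\|v(t)\|+|E(t)-E_0|\le C\varepsilon,\qquad \int_0^\infty\!\sum_n\frac{v_n^2}{\langle n\rangle^4}\,dt\le C\varepsilon^2,\qquad \int_0^\infty\!\sum_nv_n^{10}\,dt\le C\varepsilon^4.\tag{1.2}$$
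*As $t\to\infty$, the energy $E(t)$ has a limit $E_\infty$, the frequency $\dot\theta$ tends to $\omega(E_\infty)$, and $v(t)\to0$ in $\ell^p$ for every $p>2$.*

No symmetry or localization is required of the perturbation. The spectral hypothesis can be satisfied:

**Theorem 1.3.** *There exist soft, even, strictly convex polynomials $\phi$ for which (1.1) has strictly stable breathers. Moreover, every soft potential agrees near the origin with a strictly convex potential that has such breathers.*

It was suggested in [15] that a multi-breather might be made spectrally stable by a suitable choice of the relative phases. For a potential that is not even, we obtain this together with nonlinear stability.

**Theorem 1.4.** *There exist a soft, strictly convex polynomial $\phi$ and a breather $b$ with the following property. For every $N$ there are sums of $N$ arbitrarily distant translates of $b$, with phase shifts $0$ or $\pi$, that are arbitrarily close to a strictly stable breather. These multi-breathers are asymptotically stable in the sense of Theorem 1.2.*

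The slow oscillations of the relative phases in a multi-breather are well known [5,10]. In our case they modulate the mean elongation of each bump. So they emit sound and are damped.

**Remark.** Except for the degenerate case $\phi_3=\phi_4=0$, softness is necessary for (1.2). There are arbitrarily small solitary waves if $\phi_3\ne0$ [4], and arbitrarily small breathers if $\phi_3=0<\phi_4$ [7]. If one of these is placed far from $b$, it persists as long as we please and violates the last bound in (1.2). We do not treat orbital stability in those cases, breathers with internal modes, or the particular solutions of [15].

The main difficulty is that the lattice does not conserve wave momentum, so radiation could turn around and return. We bound this effect by an interaction Morawetz functional built from corrected densities, following the method of Ifrim and Tataru [17]. Here the dispersion degenerates for long waves, and these need a separate sum-of-squares identity for the modified KdV equation, related to Tao's monotonicity formula [8]. The resulting bound enters a virial estimate in the spirit of [14]. We combine it with a smoothing estimate of the type used in [9], as Cuccagna and Maeda do for NLS [18].

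Section 2 contains the estimates for small solutions, and Section 3 those for the linearized flow. They are combined in Section 4 to prove Theorem 1.2. Theorems 1.3 and 1.4 are proved in Sections 5 and 6.

## 2. Small solutions

Let $(Au)_n=\frac12(u_{n+1}+u_{n-1})$ and $D=\frac12L$, so that $A^2-D^2=1$. For $0<h\le\frac12$, set $\zeta_n=(1+h|n|)^{-1}$ and
$$|v|_{\rm loc}=\|\langle n\rangle^{-2}v\|,\qquad |v|_h^2=\|\zeta Av\|^2+h^2\|\zeta^2v\|^2.$$
The $L^2$ norms in time of $|v|_{\rm loc}$ and $|v|_h$ are denoted by $[v]$ and $[v]_h$. Constants never depend on the time interval, and they depend on $h$ only where indicated.

**Proposition 2.1.** *Let $\phi$ be soft. Assume that $\dot v=L\nabla H(v)+g$ on a bounded time interval, with $\|v\|\le\delta$ and $|g_n|\le C\langle n\rangle^{-5}|v|_{\rm loc}$. If $\delta$ is sufficiently small, depending on $h$, then*
$$\int\sum_nv_n^{10}\,dt\le C\delta^2\bigl(\delta^2+[v]^2\bigr),\qquad [v]_h^2\le C_h\delta^2+C[v]^2.$$

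### 2.1. Notation

After rescaling, $\phi''(r)=1-2r^2+O(r^3)$. Put $u_n=v_n$ for even $n$, and $u_n=\int_0^{v_n}\sqrt{\phi''}$ for odd $n$. In the new variable, $\sqrt{\phi''}=c(u)=1-u^2+O(u^3)$. The unforced equation reads
$$\dot u_n=2c(u_n)(Du)_n\quad(n\text{ odd}),\qquad \dot u_n=\int_{u_{n-1}}^{u_{n+1}}c\quad(n\text{ even}).\tag{2.1}$$
Let $X=X_1+X_3+\dots+X_9$ be the Taylor polynomial of this vector field. We also write $X$ for the derivative along it. Each $X_k$ contains a factor $Du$, and $X_1=L$.

Define
$$W_{n,m}=u_n(Au)_m-u_m(Au)_n,\qquad W_n=W_{n,n+1},\qquad W_n'=W_{n,n+2}-W_{n-1,n+1}.$$
Since $X_1W_{n,m}=W_{n+1,m}-W_{n-1,m}+W_{n,m+1}-W_{n,m-1}$, we have $W'=X_1W$. The quantity that we will bound in $L^1(dt)$ is
$$\mathcal D=\|W\|^2+\|W'\|^2+\mathcal N,\qquad \mathcal N=\|u^2D^2u\|^2+\|u(Du)^2\|^2+\|u^5\|^2.$$

A *block* of range $s\ge1$ is either a sequence $n\mapsto W_{n+i,n+j}$, or a product of $k\in\{3,4,5\}$ factors $(D^\alpha u)_{n+i}$ whose orders $\alpha$ add up to $5-k$. Here $|i|,|j|\le s$.

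**Lemma 2.2.** *Let $\|u\|\le1$. Up to a factor that is polynomial in $s$, the norm of a block is at most $\mathcal D^{1/2}$. For $k\ge3$ it is at most $\mathcal N^{1/2}+\|u\|\mathcal D^{1/2}$, in the same sense.*

**Proof.** Consider first $W_{n,n+s}$. Let $\lambda=1+s^{-2}$ and $y_n=|u_n|\bigl(|Au_n|-\lambda|u_n|\bigr)_+$. If $y_n>0$, then $|u_m|>\lambda|u_n|$ for a neighbor $m$ of $n$, and $y_n\le\lambda^{-2}y_m+|W_{n,m}|$. We iterate this along a path, which cannot turn back, and get $\|y\|\le Cs^2\|W\|$. So it suffices to show that $|W_{n,n+s}|\le Cs^6\varpi$, where $\varpi$ is the maximum of $y,|W|,|W'|$ on $[n-2,n+s+2]$.

By homogeneity, assume that the maximum of $|u|$ on $\mathcal I=[n-1,n+s+1]$ is $u_k=1$. We may then assume that $s^6\varpi$ is small. Put $\gamma=(Au)_k$ and $\epsilon=Au-\gamma u$. Then $|\gamma|\le1+2s^{-2}$ and $W_{l,m}=u_l\epsilon_m-u_m\epsilon_l$. Thus $\epsilon_k=0$, $|\epsilon_{k\pm1}|\le\varpi$, and $|W_{k-1,k+1}|\le C\varpi$. Summing $W'$ gives $|W_{l,m}|\le Cs\varpi$ for $l,m\in\mathcal I$ with $|l-m|\le2$.

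We show by induction that $|\epsilon|\le C_1s^4\varpi$ on $\mathcal I$. Suppose that this holds on $[k,l]$. Solutions of $Ax=\gamma x$ grow by at most a factor $Cs$ on $\mathcal I$. Solving $Au=\gamma u+\epsilon$ backwards to $k$, we see that $|u|\ge1/(Cs)$ at one of any two adjacent sites in $[k,l]$. From one such site to the next, $\epsilon/u$ changes by at most $Cs^3\varpi$. So $|\epsilon_i/u_i|\le Cs^4\varpi$ at such a site $i\in\{l-1,l\}$. The bound on $W_{i,l+1}$ now gives $|\epsilon_{l+1}|\le Cs^4\varpi$, with $C$ independent of $C_1$. The same argument applies to the left of $k$. This proves the claim for $W_{n,n+s}$.

Next, let $U=|u_k|$ be the maximum of $|u|$ on an interval containing $m$. Since $u_kD^2u_m-u_mD^2u_k$ is a combination of four terms $W_{i,j}$, we have
$$U^2|D^2u_m|\le|u_k^2D^2u_k|+CU\max|W_{i,j}|.$$
For $P=\sum(u_{n+1}^2+u_{n-1}^2)(Du_n)^4$, summation by parts gives
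$$P\le2\sum D(u^3)(Du)^3=-2\sum u^3D\bigl((Du)^3\bigr)\le C\|u^2D^2u\|P^{1/2}.$$
Hence $\|(Du)^3\|^2\le P\le C\mathcal N$. This bounds $U(Du_m)^2$, because $U\le|u_m|+|u_{m+1}|+2\sum|Du_i|$, with the sum taken over the interval. Finally, $U^3|Du_m|\le U^5+U(Du_m)^2$. ∎

### 2.2. Densities and forms

Write $u_n=\int_{\mathbb T}\hat u(\xi)e^{in\xi}d\xi$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $\xi\in\mathbb T^k$, let $\sigma\in(-\frac\pi2,\frac\pi2]$ be $\sum\xi_i$ modulo $\pi$. Set $c_i=\cos\xi_i$, $s_i=\sin\xi_i$, and $\Omega=\sum s_i$. A *density* of degree $k\geq2$ is a real expression
$$a(x)=\int_{\mathbb T^k}m(\xi)e^{i\sigma x}\,\hat u(\xi_1)\cdots\hat u(\xi_k)\,d\xi,\qquad x\in\mathbb R,$$
with a smooth symbol $m$ supported in $|\sigma|<1$. We take $m$ symmetric when convenient, and allow finite sums over $k$. As a polynomial in the $u_n$, a density has coefficients that decrease rapidly in $|n-x|$.

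A *form* is the integral of a density. It is determined by the symbol on $\Gamma_k=\{\sigma=0\}$. This set has two components $\Gamma_k^0$ and $\Gamma_k^\pi$, on which $\sum\xi_i=0$ and $\sum\xi_i=\pi$. The operations $\partial_x$ and $X_1$ multiply the symbol by $i\sigma$ and $2i\Omega$. In particular, a density with integral zero is the $x$-derivative of a density. The integral of a product of two densities is a form.

If $a_n$ is a polynomial in translates of $u_n$, with rapidly decreasing coefficients that are $2$-periodic in $n$, then $\sum a_n$ is a form. As its density we take $\sum_n\psi(x-n)a_n$, where $\hat\psi$ is an even cutoff function in $(-1,1)$ that equals $1$ near $0$.

Substituting $u_n=R(n)+(-1)^nS(n)$, with polynomials $R$ and $S$, turns a density into a series in the derivatives $R_l=\partial_x^lR$ and $S_l=\partial_x^lS$. We call this its *expansion*. It encodes the Taylor series of $m$ at the *corners* $\{0,\pi\}^k$. In the expansion of a lattice expression $a_n$, passing to the density deletes the terms with a factor $(-1)^n$.

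We give $R_l$ the *weight* $1+l$ and $S_l$ the weight $4+l$. Terms of weight at least $d$ are denoted by $O_d$. Every block is $O_5$. A form is $O_d$ if its symbol on $\Gamma_k$ vanishes to order $d-k-3l$ at each corner with $l$ entries $\pi$.

The reflection $u_n\mapsto u_{-n}$ and the velocity reversal $u_n\mapsto(-1)^{n+1}u_n$ both change the sign of $X$. They map $m(\xi)$ to $m(-\xi)$ and to $\pm m(\xi_1+\pi,\dots,\xi_k+\pi)$. All forms and densities below have a definite parity under each of them; where a choice is involved, this is achieved by averaging. The words even and odd will refer to the reflection.

The symbol of a block is, up to translations, either $c_i-c_j$ on a pair of variables, or a monomial of degree $5-l$ in the $s_i$ on a set of $l\in\{3,4,5\}$ variables. We call a form *good* if it has a symbol in the ideal generated by the products of two block symbols on disjoint sets of variables. We call it *small* if these products can be chosen to leave at least one variable unused. Expanding the smooth coefficients in Fourier series and using Lemma 2.2, we find:

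- A good form has a density $G=O_{10}$ with $\int|G|\le C\mathcal D$. Such a density will be called good.
- A small form is bounded by $C\|u\|\mathcal D$.

Finally, an expansion is *admissible* if its terms without $S$ are $O_7$ and its other terms are $O_9$.

### 2.3. Division

**Lemma 2.3.** *Let $M$ be a form of degree $k$.*

*(a) If $k\ge4$, and $M$ is odd and $O_{10}$, then $M-X_1M'$ is good for some form $M'$ with admissible expansion. If $k\ge6$, then $M'=0$.*

*(b) Let $k\ge6$, and let $M$ be even and $O_{11}$. If $k=6$, assume that its symbol vanishes on the diagonal $(\xi,\xi,\xi,-\xi,-\xi,-\xi)$. Then $M-X_1M'$ is small for some $M'$ whose symbol vanishes near the corners. If $k\ge7$, then $M'=0$.*

**Proof.** By a partition of unity, it suffices to work near one point of $\Gamma_k$. Velocity reversal carries the arguments at $(0,\dots,0)$ and $(0,\dots,0,\pi)$ to the corners with $0$ and $\pi$ exchanged. These four corners and their permutations will be called special.

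*Degree four.* On $\Gamma_4^0$ we have
$$\Omega=4\prod_{i<j\le3}\sin\tfrac12(\xi_i+\xi_j).\tag{2.2}$$
So a symmetric symbol that vanishes at all points $(\xi,-\xi,\eta,-\eta)$ is divisible by $\Omega$. This applies to every odd symbol. The division lowers the order at $0$ by three, so the quotient is admissible.

On $\Gamma_4^\pi$, some product $(c_i-c_j)(c_l-c_m)$ with distinct indices is nonzero, unless three of the $c_i$ agree. In that case the point is $(\xi,\xi,\xi,\pi-3\xi)$ or $(\xi,\xi,-\xi,\pi-\xi)$, up to order. Then $\Omega$ equals $\sin\xi\,(6-4\sin^2\xi)$ or $2\sin\xi$, which is nonzero except at corners. At $(0,0,0,\pi)$ the good ideal contains $c_1-c_2$ and $c_2-c_3$, and $\Omega$ has linear part $2(\xi_1+\xi_2+\xi_3)$. On the kernel of this linear part, $\xi_1^2-\xi_2^2$ and $\xi_2^2-\xi_3^2$ are coprime, so they generate all cubics. By Nakayama's lemma, a germ of order three is good modulo $\Omega$ times a germ of order two. This is what is claimed.

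*Degree $k\ge5$, away from the special corners.* Suppose that the $c_i$ are not all equal. Then there is a pair with $c_i\ne c_j$ such that the other entries are neither all $0$ nor all $\pi$. Indeed, if for a first choice they are all $0$, say, then $\xi_i,\xi_j\ne0$, and we exchange $j$ with another index. Among the other entries there is now either a pair with $c_l\ne c_m$ or a triple with some $s_l\ne0$. So every germ is good, and it is small if $k\ge6$.

If all $c_i$ are equal, then all $s_i=\pm s_1$ are nonzero. So every germ is good for $k\ge6$ and small for $k\ge7$. For $k=5$, and for $k=6$ off the diagonal, we can divide by $\Omega$. The diagonal is cut out transversally by the functions $c_i-c_j$. So a germ that vanishes on it is small.

*The corner $(0,\dots,0,\pi)$.* In case (a), the symbol is a combination of monomials of degree $(7-k)_+$ in $s_1,\dots,s_{k-1}$. Pair $\xi_k$ with a variable that is absent from the monomial. The remaining variables contain the second block. In case (b), first set aside one absent variable.

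*The corner $0$.* Using $\sigma=0$, every monomial of degree at most four is a combination of monomials with exponents at most two. These split into two block symbols. This proves (a) for $k\ge6$ and (b) for $k\ge7$.

In the two remaining cases, it suffices to show that the symbol lies in the ideal $\mathcal J$ generated by $\sigma$ and by the products $(\xi_i^2-\xi_j^2)\xi_l\xi_m$ with $l,m\notin\{i,j\}$. Call a homogeneous polynomial reduced if all its exponents are at most three. Two reduced monomials of degree $d\ge5$ with the same set of odd exponents are congruent modulo $\mathcal J$. To see this, move one square at a time. The only move not covered by a generator is $\xi_i^3\xi_j\xi_l\to\xi_i\xi_j^3\xi_l$, and it can be made through a fourth variable. Consequently, a reduced polynomial of degree $d\ge5$ that vanishes on the cube $\{\pm1\}^k$ belongs to $\mathcal J$.

Now let $(k,d)$ be $(5,5)$, $(6,6)$ or $(6,7)$. Let $P$ be reduced of degree $d$ and vanish at those points of the cube where $\sigma=0$. On the cube we can write $P=\sigma P'$, with $P'$ homogeneous of degree $d-1$ and with exponents at most two. Thus $P\in\mathcal J$. Note also that every polynomial of degree five or six is congruent to a reduced one modulo $\sigma$.

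For $k=5$, the function $\sigma$ has no zero on the cube. So all quintics lie in $\mathcal J$, which proves (a).

For $k=6$, the symbol is even and therefore vanishes to order six. For each pair $\pm\epsilon$ of zeros of $\sigma$ on the cube, let $P_\epsilon$ be a sextic with exponents at most two that represents the indicator function of this pair. The symbol is congruent to $\sum m_\epsilon P_\epsilon$, with smooth $m_\epsilon$. By hypothesis, $m_\epsilon$ vanishes on the line $\mathbb R\epsilon$. So it is a combination of linear functions $\lambda$ with $\lambda(\epsilon)=0$, and $\lambda P_\epsilon\in\mathcal J$. ∎

### 2.4. An almost conserved momentum

Let $\mathcal K$ be the derivative along the mKdV flow $\mathcal KR=-R_3+6R^2R_1$. Direct differentiation gives $\mathcal KR^2=\partial_x\alpha$ and $\mathcal K\rho=\partial_x\beta$, where
$$\begin{aligned}
\alpha&=R_1^2-2RR_2+3R^4,\qquad\qquad \rho=R_2^2+10R^2R_1^2+2R^6,\\
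\beta&=R_3^2-2R_2R_4-20R^2R_1R_3+16R^2R_2^2+20RR_1^2R_2+R_1^4-12R^5R_2+90R^4R_1^2+9R^8.
\end{aligned}$$
The right side of (2.1) is $2\bigl(c(R)+O_4\bigr)Du$ for both parities of $n$. So $X'=X-2\partial_x$ satisfies
$$X'R=-\tfrac13\mathcal KR+O_5,\qquad X'S=-4S_1+O_6.\tag{2.3}$$
In particular, $X'$ maps admissible expansions to $O_{10}$.

Let $e=R^2+O_4$ be the density of the ninth-degree Taylor polynomial of $2H$. By conservation of energy, $\int Xe$ has only terms of degree at least ten. Thus
$$Xe=\partial_xJ+G,\qquad J=2e-\tfrac13\alpha+O_5,\tag{2.4}$$
with $G$ good. Set $f(\xi)=3\cos\xi-\cos^3\xi$, so that $f'=-3\sin^3\xi$.

**Lemma 2.4.** *There is an even density $p$, without cubic part, such that $Xp=\partial_x\tau+G'$ with $G'$ good, and*
$$e\tau-Jp=\tfrac14(R^2\beta-\alpha\rho)+16R^2S^2+O_{11}.\tag{2.5}$$
*Its quadratic symbol vanishes near $\Gamma_2^\pi$, and near $\Gamma_2^0$ it equals*
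$$\tfrac12\bigl(f(\xi_1)+f(\xi_2)\bigr)+\tfrac34(c_1-c_2)^2(c_1+c_2).$$

**Proof.** This symbol is $2-\frac34\xi_1^2\xi_2^2+O(|\xi|^6)$ at $0$, and it equals $-2$ to fourth order at $(\pi,\pi)$. In degrees four to six, we prescribe finitely many Taylor coefficients at $0$ and $(0,\dots,0,\pi)$, so that
$$\eta:=2e-p=\tfrac34\rho+4S^2+\text{admissible terms}.\tag{2.6}$$
We extend these symbols so that $p$ changes sign under velocity reversal. By (2.3),
$$X'\eta=-\partial_x\bigl(\tfrac14\beta+16S^2\bigr)+O_{10}.$$
So $\int Xp$ is $O_{10}$. It is odd and has no terms of degree less than four. By Lemma 2.3(a), it becomes good after admissible corrections to $p$ in degrees four and five. These preserve (2.6). Since $G$ and $G'$ are $O_{10}$, it follows that $2J-\tau=2\eta-\frac14\beta-16S^2+O_9$. Inserting this and (2.4) into $e\tau-Jp=J\eta-e(2J-\tau)$ yields (2.5). ∎

### 2.5. A monotone functional

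Let $I_0=\frac12\iint\operatorname{sgn}(x-y)\,e(x)p(y)\,dx\,dy$. Then
$$XI_0=\mathcal F+O(\|u\|^2\mathcal D),\qquad \mathcal F=\int(e\tau-Jp)\,dx.$$
We compare $\mathcal F$ with a sum of squares. Let $Z_n=u_{n-1}u_{n+1}-u_n^2-\frac{21}{16}u_n^4$, and
$$\mathcal M=\tfrac14\sum_n(Z_{n+1}-Z_n)^2+\tfrac12\|DZ\|^2+\tfrac34\Bigl[\tfrac12\|u^2D^2u\|^2+\tfrac32\|u(Du)^2\|^2+\tfrac{167}{16}\|u^3Du\|^2+\|u^5\|^2\Bigr].$$

**Lemma 2.5.** *There are forms $C_4$ and $C_6$, of degrees four and six, such that $\mathcal F-\mathcal M-X(C_4+C_6)$ is small.*

**Proof.** *Long waves.* Put $\Theta=RR_3-R_1R_2-\frac{21}4R^3R_1$. Modulo total derivatives,
$$\begin{aligned}
R^2\beta-\alpha\rho&\simeq3R^2R_3^2-3R_1^2R_2^2+33R^4R_2^2-129R^2R_1^4+114R^6R_1^2+3R^{10},\\
\mathcal K(RR_1^3)&\simeq-9R_1^2R_2^2-3RR_2^3+24R^2R_1^4,\\
\Theta^2&\simeq R^2R_3^2+2R_1^2R_2^2+RR_2^3+\tfrac{21}2R^4R_2^2-\tfrac{105}2R^2R_1^4+\tfrac{441}{16}R^6R_1^2.
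\end{aligned}$$
Therefore
$$R^2\beta-\alpha\rho\simeq\mathcal K(RR_1^3)+3\bigl[\Theta^2+\tfrac12R^4R_2^2+\tfrac32R^2R_1^4+\tfrac{167}{16}R^6R_1^2+R^{10}\bigr].$$
We have $Z_{n+1}-Z_n=\Theta+8(-1)^nRS+O_6$ and $DZ=\Theta+O_6$. Together with (2.3) and (2.5), this gives
$$\mathcal F-\mathcal M=-\tfrac34X\!\int RR_1^3+O_{11}.\tag{2.7}$$

*Quartic terms.* The quartic symbols of $\mathcal F$ and $\mathcal M$ vanish on $\Gamma_4^\pi$. We evaluate them at $(\xi_1,-\xi_1,\xi_2,-\xi_2)$. The quadratic symbols of $J$ and $\tau$ are $2\Omega/\sigma$ times those of $e$ and $p$. So only the pairing of $\xi_i$ with $-\xi_i$ contributes to $\mathcal F$, and it gives $\frac13(c_1-c_2)\bigl(f(\xi_1)-f(\xi_2)\bigr)$. With $c_\pm=\cos(\xi_1\pm\xi_2)$, the value for $\mathcal M$ is
$$\tfrac16\sum_\pm(1-c_\mp)^2(1-c_\pm)(2+c_\pm)=\tfrac13(c_1-c_2)^2(3-c_1^2-c_1c_2-c_2^2).$$
The two values agree. By (2.2), the quartic part of $\mathcal F-\mathcal M$ equals $X_1C_4$ for some $C_4$. By (2.7), $C_4$ is $-\frac34\int RR_1^3$, up to terms $O_8$ without $S$ and terms with at least two factors $S$. Hence $\mathcal E=\mathcal F-\mathcal M-XC_4$ is even, is $O_{11}$, and has no terms of degree less than six.

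*The diagonal.* By Lemma 2.3(b), it remains to show that the sextic symbol of $\mathcal E$ vanishes on the diagonal. Fix $\xi\in(0,\pi)$ and let $\vartheta=\xi n+\theta$. Since $\sin\xi$ and $3\sin\xi\pm\sin3\xi$ are nonzero, there is an approximate wave
$$u=a\cos\vartheta+a^3u',\qquad X(u)=\nu\partial_\theta u+O(a^4),\qquad\nu=2\sin\xi+O(a^2),$$
where $u'$ is a combination of $\cos3\vartheta$, $(-1)^n\cos\vartheta$ and $(-1)^n\cos3\vartheta$. Denote by $\langle\cdot\rangle$ the mean over $\theta$ and space of a density, or of the density of a form, evaluated on this wave. We have to show that $\langle\mathcal E\rangle=O(a^7)$.

Clearly $\langle XC_4\rangle=O(a^7)$. All $W_{n,m}$ are $O(a^4)$. So good densities are $O(a^6)$, and
$$\langle\mathcal M\rangle=\tfrac34\bigl(\tfrac12\cdot\tfrac5{16}+\tfrac32\cdot\tfrac1{16}\bigr)a^6\sin^4\xi+O(a^7)=\tfrac3{16}a^6\sin^4\xi+O(a^7).$$
Since $\nu\partial_\theta(e,p)=\partial_x(J,\tau)+O(a^5)$, the nonzero harmonics cancel in $\langle\mathcal F\rangle$ up to $O(a^7)$. Thus, with $V=2\cos\xi$,
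$$\langle\mathcal F\rangle=\langle e\rangle\langle\tau-Vp\rangle-\langle p\rangle\langle J-Ve\rangle+O(a^7).$$
The quadratic parts of $\tau-Vp$ and $J-Ve$ have mean $O(a^6)$.

For the quartic parts, note that the translation-invariant part of $X_3$ has the symbol $-\frac i3\bigl(s_1+s_2+s_3+\sin(\xi_1+\xi_2+\xi_3)\bigr)$. Denote its value at $(\xi+y,\xi+y,-\xi+y)$ by $i\gamma(y)$, so that $\gamma(0)=-\frac23\sin\xi$. At the point $(\xi+y,\xi+y,-\xi+y,-\xi+y)$, the quartic part of $Xp=\partial_x\tau+G'$ reads
$$4y(\tau_4-Vp_4)=f(\xi+y)\gamma(y)-f(\xi-y)\gamma(-y)+O(y^2).$$
Hence $\langle\tau-Vp\rangle=\frac3{16}a^4\bigl(f'\gamma(0)+f\gamma'(0)\bigr)+O(a^5)$. The same holds for $J-Ve$, with $f$ replaced by $1$. To leading order, $\langle e\rangle=\frac12a^2$ and $\langle p\rangle=\frac12a^2f$. We obtain
$$\langle\mathcal F\rangle=\tfrac3{32}a^6f'\gamma(0)+O(a^7)=\tfrac3{16}a^6\sin^4\xi+O(a^7),$$
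as required. ∎

We have $Z_{n+1}-Z_n=2W_n-\frac{21}{16}(u_{n+1}^4-u_n^4)$. The symbol of $u_{n+1}^4-u_n^4$ lies in the ideal generated by the $s_i$ and the $c_i-c_j$. So Lemma 2.2 gives $\|W\|^2+\mathcal N\le C\mathcal M+C\|u\|^2\mathcal D$. It also gives
$$X\langle W,W'\rangle\ge\|W'\|^2-C\mathcal D^{1/2}\bigl(\|W\|+\mathcal N^{1/2}+\|u\|\mathcal D^{1/2}\bigr).$$
Let $I=I_0-C_4-C_6+\epsilon\langle W,W'\rangle$, with a small fixed $\epsilon>0$. For small $\|u\|$ we conclude that
$$XI\ge C^{-1}\mathcal D,\qquad|I|\le C\|u\|^4,\qquad\Bigl|\frac{\partial I}{\partial u_n}\Bigr|\le C\|u\|^2\sum_m\frac{|u_m|}{\langle n-m\rangle^4}.\tag{2.8}$$

### 2.6. Proof of Proposition 2.1

By (2.8), the Taylor remainder of (2.1) contributes $O(\delta^3\mathcal D)$ to $\dot I$, and the forcing contributes $O(\delta^2|v|_{\rm loc}^2)$. Therefore
$$\int\mathcal D\,dt\le C\delta^2\bigl(\delta^2+[v]^2\bigr),\tag{2.9}$$
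which includes the first claim.

Let $\varphi$ be the odd function with $\varphi'=\zeta_n^2$ on $(n-\frac12,n+\frac12)$. Let $p_{\ge4}$ be $p$ without its quadratic part, and set
$$\mathcal V=\mathcal V_2+\int\varphi\,p_{\ge4}\,dx,\qquad\mathcal V_2=\sum_n\varphi(n+\tfrac12)\bigl(2u_nu_{n+1}+Du_nDu_{n+1}\bigr).$$
Summation by parts gives $X_1\mathcal V_2=-2Q(u)-Q(Du)$, where $Q(u)=\sum\zeta_n^2(u_n^2+u_{n-1}u_{n+1})$. For $n\ne0$ we have $\zeta_n^2=(1-h^2\zeta_n^2)\zeta_{n-1}\zeta_{n+1}$. So, with $z=\zeta u$,
$$2Q(u)=\sum_n\Bigl[(1-h^2\zeta_n^2)(z_{n-1}+z_{n+1})^2+h^2\zeta_n^2(z_{n-1}^2+z_{n+1}^2)\Bigr]+O(|u|_{\rm loc}^2)\ge C^{-1}|u|_h^2-C|u|_{\rm loc}^2.$$

If $\varphi$ is replaced by $1$, then $\mathcal V$ becomes $\int p$. So the expression $X\mathcal V-X_1\mathcal V_2-\int\varphi G'$ vanishes for constant $\varphi$, and its coefficients involve only differences of $\varphi$. Its terms have degree at least four. Using $u=A^2u-D^2u$, we can bound it by
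$$C\sum\zeta^2u^4\le C\sum\zeta^2\bigl[(Au)^4+(Du)^4\bigr]\le C\delta^2|u|_h^2+C\|\zeta^2u\|\mathcal D^{1/2}.\tag{2.10}$$

Since $|\varphi|\le C_h$, the term $\int\varphi G'$ and the Taylor remainder contribute at most $C_h\mathcal D$ to $\dot{\mathcal V}$. Since $|\varphi(x)|\le|x|$, the forcing contributes at most $C|v|_{\rm loc}^2$. By (2.10) we also have $|v|_h^2\le C|u|_h^2+C_h\mathcal D$. Altogether,
$$-\dot{\mathcal V}\ge C^{-1}|v|_h^2-C|v|_{\rm loc}^2-C_h\mathcal D.$$
The second claim follows by integration, using $|\mathcal V|\le C_h\delta^2$ and (2.9). ∎

## 3. The linearized flow

In this section $b$ is strictly stable, and $\phi$ need not be soft. We call an operator *localized* if its matrix elements are $O(e^{-\kappa|n|-\kappa|m|})$ for some $\kappa>0$.

### 3.1. Removing the trivial modes

The linearized equation is $\dot y=Lay$, with the diagonal operator $a=\nabla^2H(b)$. Let $b_1=\partial_\theta b$ and $b_2=\partial_Eb$. Dual vectors are given by
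$$b_2^*=\nabla H(b),\qquad b_1^*=\|b_1\|^{-2}\bigl(b_1-\langle b_1,b_2\rangle b_2^*\bigr).$$
Note that $\omega b_1=Lb_2^*$. Put $\lambda_i=\omega\partial_\theta b_i^*-aLb_i^*$, so that $\lambda_2=0$. We use the modified equation
$$\dot y=\bigl(L+B(\omega t)\bigr)y,\qquad By=L(a-1)y-\sum_i\langle\lambda_i+b_i^*,y\rangle b_i.\tag{3.1}$$
The operator $B$ is localized, and $\langle b_i^*,y\rangle$ decays like $e^{-t}$ along (3.1). On the invariant bundle $\mathcal Z(\theta)=\{b_1^*,b_2^*\}^\perp$, the solutions agree with those of the linearized equation up to multiples of $b_1$. By Definition 1.1(a), the time-$T$ map of (3.1) has no eigenvector in $\mathcal Z$. It is a compact perturbation of the unitary operator $e^{TL}$, so its spectral radius is at most $1$.

### 3.2. Local decay

Following [1], we consider $2\pi$-periodic solutions $Y(\theta)$ of
$$(z+\omega\partial_\theta-L)Y=F,\qquad\operatorname{Re}z\ge0,\quad|\operatorname{Im}z|\le\omega/2.\tag{3.2}$$
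We write $|Y_n|$ for the norm in $L^2(d\theta)$ and $Y^k$ for the $k$-th harmonic. Let $\mu(z)$ be the root of $\mu-\mu^{-1}=z$ with $|\mu|<1$ for $\operatorname{Re}z>0$, extended by continuity. Then $|\mu|=1$ only on $[-2i,2i]$. Set $\mu_k=\mu(z+ik\omega)$. Since $\omega>4$, the numbers $|\mu_k|$ with $k\ne0$ are bounded away from $1$. We call $Y$ *outgoing* if
$$Y_{n+1}^k-\mu_kY_n^k=\sum_{m>n}(-\mu_k)^{m-n}F_m^k,\qquad Y_{n-1}^k+\mu_kY_n^k=-\sum_{m<n}\mu_k^{n-m}F_m^k.\tag{3.3}$$
Factoring $z-L$ shows that square-summable solutions are outgoing. So are bounded solutions for $z=\pm2i$, if $F$ decays exponentially. From (3.3) we get
$$|Y_n|\le|Y_0|+|n|\sum_m|F_m|.\tag{3.4}$$

**Lemma 3.1.** *An outgoing solution with $F=BY$ and at most linear growth is zero.*

**Proof.** The function $e^{zt}Y(\omega t)$ solves (3.1), so $\langle b_i^*,Y\rangle=0$. By (3.3), up to exponentially small terms, $Y_n$ equals $c_+\mu_0^n$ for $n>0$ and $c_-(-\mu_0)^{|n|}$ for $n<0$. It suffices to show that $Y$ is square-summable. This is clear unless $z=i\lambda$ with $|\lambda|\le2$.

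If $\lambda=0$, then $\mu_0=-1$. Since $\omega b_1=Lb_2^*$, we can write $(BY)^0=L\tilde F$ with $\tilde F$ decaying. So $Y^0+\tilde F$ is $2$-periodic, and this forces $c_\pm=0$.

If $\lambda\ne0$, we add a periodic multiple of $b_1$ to $Y$, so that $e^{zt}Y$ solves the linearized equation. The case $\lambda=\pm2$ is then excluded by Definition 1.1(b). For $|\lambda|<2$, the quantity
$$\sum_k(\lambda+k\omega)^{-1}\operatorname{Re}\Bigl[(aY)_n^k\,\overline{(aY)_{n+1}^k}\Bigr]$$
is independent of $n$, because $a$ is real. Its limits at $\pm\infty$ are $\pm\lambda^{-1}|c_\pm|^2\operatorname{Re}\mu_0$. Since $\operatorname{Re}\mu_0\ne0$, we get $c_\pm=0$. ∎

**Proposition 3.2.** *If $\dot y=(L+B)y+g$ on $[t_0,t_1]$, then*
$$[y]\le C\sum_n\bigl(|y_n(t_0)|+\|g_n\|_{L^2(dt)}\bigr).$$

**Proof.** Let $0<\operatorname{Re}z\le1$, and let $Y$ be outgoing with $F=BY+G$. We claim that
$$|Y_n|\le C\langle n\rangle\sum_m|G_m|.\tag{3.5}$$
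Otherwise, by (3.4), there is a sequence of solutions with $\sup\langle n\rangle^{-2}|Y_n|=1$ and $\sum|G_m|\to0$. They satisfy $|Y_n|\le C\langle n\rangle$, and (3.2) bounds $\partial_\theta Y_n$. So a subsequence converges at every site to a nonzero solution of the kind excluded by Lemma 3.1.

By subtracting a cutoff function times $y(t_0)$, we may assume that $y(t_0)=0$. Extend $g$ by zero and $y$ by the equation, and put
$$Y(\omega t)=\sum_{m\in\mathbb Z}e^{-z(t+mT)}y(t+mT).$$
The series converges in $\ell^2$, by our bound on the spectral radius. Define $G$ from $g$ in the same way. Take the $L^2$ norm of (3.5) in $\operatorname{Im}z$ and let $\operatorname{Re}z\to0$. By Plancherel's theorem, $\|y_n\|_{L^2}\le C\langle n\rangle\sum_m\|g_m\|_{L^2}$, and the claim follows. ∎

### 3.3. An invariant quadratic form

**Proposition 3.3.** *There is a smooth periodic family of symmetric operators $K(\theta)$, with $K-1$ and $\partial_\theta K$ localized, such that $\langle y,Ky\rangle$ is constant along solutions of (3.1) in $\mathcal Z$. On $\mathcal Z$ we have $\langle y,Ky\rangle\ge C^{-1}\|y\|^2$.*

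**Proof.** By Definition 1.1(a) and the analytic Fredholm theorem, the spectrum of $\Phi$ is the arc $\{e^{i\lambda T}:|\lambda|\le2\}$. The function $\gamma(z)=\log z/\bigl(T(z-1)\bigr)$ is holomorphic near this arc. For solutions $y,y'$ of the linearized equation, let $\tilde y$ be the solution with $\tilde y(0)=\gamma(\Phi)y(0)$. Consider
$$\int_s^{s+T}\bigl\langle a(\omega t)\tilde y(t),y'(s)\bigr\rangle\,dt.$$
Since $L^*=-L$, the derivative in $s$ is zero. The expression vanishes for $y=b_1$, because $ab_1=\partial_\theta b_2^*$. It vanishes for $y'=b_1$, because $\omega b_1=Lb_2^*$ and $\langle b_2^*,\tilde y\rangle$ is constant. Let $K(\omega s)$ represent its symmetric part, as a form in $y(s)$ and $y'(s)$. Then $K$ has the stated invariance.

For $a=1$ this construction yields the identity operator. The linearized flow differs from $e^{tL}$ by a localized operator, by Duhamel's formula. The resolvent identity gives the same for $\gamma(\Phi)-\gamma(e^{TL})$. So $K-1$ and its derivative are localized.

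If $y(t_0)\in\mathcal Z\cap\ell^1$, then $|y|_{\rm loc}\to0$ along a sequence of times, by Proposition 3.2. Hence $K\ge0$ on $\mathcal Z$. The null space of this form is finite-dimensional and invariant under the time-$T$ map of (3.1). It is trivial, since that map has no eigenvector in $\mathcal Z$. Coercivity follows because $K-1$ is compact. ∎

## 4. Nonlinear stability

**Proof of Theorem 1.2.** As long as $w$ is near the orbit, the implicit function theorem gives a decomposition $w=b(\theta,E)+v$ with $\langle b_i^*(\theta,E),v\rangle=0$. Let $\delta$ be the maximum of $\|v\|+|E-E_0|$ on $[0,t_1]$, and assume that $\delta$ is small. Differentiating the constraints, we find
$$\dot\theta=\omega(E)+\langle\lambda_1,v\rangle+O(|v|_{\rm loc}^2),\qquad\dot E=O(|v|_{\rm loc}^2).\tag{4.1}$$
It follows that, with $B$ taken at the energy $E_0$,
$$\dot v=L\nabla H(v)+B(\theta)v+O\bigl(\delta e^{-\kappa|n|}|v|_{\rm loc}\bigr).\tag{4.2}$$
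In particular, Proposition 2.1 applies.

Let $\chi=\zeta^3$ and $y=\chi v$, and use $\theta/\omega(E_0)$ as the time variable. Then $y$ satisfies the equation of Proposition 3.2, with
$$g=[\chi,L]v+O\bigl(\delta\chi_n(|v_{n-1}|+|v_{n+1}|)\bigr)+O\bigl((h+\delta)e^{-\kappa|n|}|v|_{\rm loc}\bigr).$$
The commutator is
$$([\chi,L]v)_n=2(\chi_n-\chi_{n+1})(Av)_n+(\chi_{n+1}-2\chi_n+\chi_{n-1})v_{n-1}.$$
The first coefficient is $O(h\zeta_n^4)$. The second is $O(h^2\zeta_n^5)$ for $n\ne0$, and $O(h)$ for $n=0$. For $\delta\le h^2$, the Cauchy-Schwarz inequality gives $\sum\|g_n\|_{L^2}\le Ch^{1/2}[v]_h+Ch[v]$. Considering $|n|\le1/h$ and $|n|>1/h$ separately, we also have $[v]\le C[y]+Ch[v]_h$. So Propositions 3.2 and 2.1 yield
$$[v]\le C_h\delta+Ch^{1/2}[v]_h+Ch[v]\le C_h\delta+Ch^{1/2}[v].$$
We now fix $h$ small and conclude that $[v]\le C\delta$.

Next, let $\mathcal H=2H(v)+\langle v,(K(\theta)-1)v\rangle$. The vector $v$ differs from an element of $\mathcal Z(\theta)$ by multiples of $b_1$ and $b_2$ of size $O(\delta|v|_{\rm loc})$. So $\mathcal H$ is comparable to $\|v\|^2$. The first term in (4.2) conserves $H(v)$, so all terms of $\dot{\mathcal H}$ are localized. Their quadratic part vanishes on $\mathcal Z$, by Proposition 3.3. Thus $|\dot{\mathcal H}|\le C\delta|v|_{\rm loc}^2$.

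Together with (4.1), this gives $\delta^2\le C\varepsilon^2+C\delta^3$. By continuity, $\delta\le C\varepsilon$ for every $t_1$, and the solution is global. The bounds (1.2) now follow from $[v]\le C\delta$ and Proposition 2.1. The function $\sum v_n^{10}$ is integrable and has a bounded derivative, so it tends to zero. Interpolation gives decay in $\ell^p$ for all $p>2$. The limits of $E$ and $\dot\theta$ follow from (4.1). ∎

## 5. Existence of stable breathers

### 5.1. Reversible breathers

Write $\phi'(r)=r+g(r)$. The strains satisfy $\ddot r=\Delta(r+g(r))$, where $\Delta$ is the lattice Laplacian. We look for *reversible* breathers, meaning that $r$ is even in $\theta$. For $\omega>2$, these are the even, decaying solutions of
$$r=\mathcal G_\omega g(r).\tag{5.1}$$
Here $\mathcal G_\omega=-1$ on the zeroth harmonic. On a harmonic with frequency $\nu=k\omega\neq0$, it is convolution with
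$$(1-4\nu^{-2})^{-1/2}\varsigma(\nu)^{|j|}-\delta_{j0},\qquad\varsigma+\varsigma^{-1}=2-\nu^2,\quad|\varsigma|<1.\tag{5.2}$$
We solve (5.1) in exponentially weighted spaces of sequences with values in $H^1(\mathbb T)$.

Suppose that a reversible family is parametrized by $\omega>4$, and that $E'(\omega)\ne0$. Then $(\Phi-1)b_2$ is a nonzero multiple of $b_1$. This Jordan chain cannot be extended, since $b_2^*$ annihilates the range of $\Phi-1$. Also, time reversal inverts the eigenvalues. So strict stability is equivalent to the following condition on Floquet solutions $e^{zt}Y(\omega t)$ of the linearized equation, with $z$ as in (3.2).

**(S)** *If $Y$ is square-summable, or if $z=\pm2i$ and $Y$ is bounded, then the solution is a multiple of $b_1$.*

For use in Section 6, we call a breather *transparent* if no nonzero Floquet solution with $0\ne z\in[-2i,2i]$ has at most linear growth and tends to zero as $n\to-\infty$. For such a solution, the nonzero harmonics satisfy (3.3), while
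$$|Y_n^0|\le C\sum_{m<n}(n-m)|F_m|.\tag{5.3}$$

**Proposition 5.1.** *A reversible, strictly stable, transparent breather with $E'(\omega)>0$ persists, with these properties, under perturbations of $\phi$ that are $O(r^3)$ and small in $C^3$ near the range of its strains.*

**Proof.** On even functions, $1-\mathcal G_\omega g'(r)$ is a compact perturbation of the identity. Its kernel is trivial by (S), since the strain part of $b_1$ is odd. So the family persists, and $E'$ and $B$ depend continuously on $\phi$.

Suppose that (S) fails for a sequence of potentials tending to $\phi$. Projecting along $b_1$ and $b_2$ gives nonzero outgoing solutions with $F=BY$. As in the proof of Proposition 3.2, they have a nonzero limit after normalization. This contradicts Lemma 3.1.

If transparency fails, we argue in the same way with (5.3). The limit decays at $-\infty$. For $z\ne0$ it contradicts transparency. For $z=0$ it is square-summable, by the $2$-periodicity used in Lemma 3.1, and hence zero. ∎

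### 5.2. A chain with one active bond

Let $\psi\ge0$ be smooth, even and convex, and vanish precisely on $[-1,1]$. The period of the oscillator $\ddot\varrho=-2\psi'(\varrho)$ tends to infinity as the amplitude decreases to $1$. So it has negative derivative on some interval of amplitudes in $(1,\frac32)$. Let $[\omega_1,\omega_2]$ be a compact interval of corresponding frequencies $\tilde\omega$. Let $\varrho(\theta)$ be the even profile with $\varrho(0)>0$. Consider
$$\phi_*(r)=\tfrac12r^2+\Lambda^2\psi(r),\qquad\omega=\Lambda\tilde\omega.$$

**Proposition 5.2.** *For large $\Lambda$ and all $\tilde\omega\in[\omega_1,\omega_2]$, the potential $\phi_*$ has a reversible, strictly stable, transparent breather with $E'(\omega)>0$.*

**Proof.** Let $\mathbf k=-i\partial_\theta$. If only $r_0$ leaves $[-1,1]$, then (5.1) reduces to
$$P(\omega\mathbf k)r_0=\Lambda^2\psi'(r_0),\qquad P(\nu)=\tfrac14\nu^2\bigl(1+\sqrt{1-4\nu^{-2}}\bigr)-1.$$
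The function $P(\nu)-\frac12\nu^2$ is bounded on $\mathbb C\setminus[-2,2]$. The implicit function theorem, applied to even functions with odd harmonics, gives a solution $r_0=\varrho+O(\Lambda^{-2})$. By (5.2), $r_{\pm1}\to-\frac12\varrho$ as $\Lambda\to\infty$, and the other strains tend to zero. So they do stay in $(-1,1)$. The function $\Lambda^{-2}E$ converges in $C^1[\omega_1,\omega_2]$ to the energy of the oscillator. Thus $E'>0$.

Consider a Floquet solution as in (S) or in the definition of transparency. Let $z=i\omega\beta$, and let $R$ be its strain part. Then
$$\bigl[\Lambda^{-2}P(\omega(\mathbf k+\beta))-\psi''(r_0)\bigr]R_0=0.\tag{5.4}$$
For $\nu=\omega\beta\in[-2,2]$, the zeroth harmonic has to be interpreted as follows. Let $\gamma$ be the mean of $\Lambda^2\psi''(r_0)R_0$. The stress $f=R^0+\gamma\delta_0$ satisfies $(\nu^2+\Delta)f=\nu^2\gamma\delta_0$. If $f$ decays at $-\infty$, then $f_0=0$, so (5.4) holds with $P(\nu)=-1$. If $\nu=\pm2$ and $f$ is bounded, then $\gamma=0$, so it holds with $P(\nu)=0$. In all cases, $R_0=0$ implies that the solution vanishes.

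The operator in (5.4) preserves the parity of harmonics. It differs by $O(\Lambda^{-2})$ in norm from the Hill operator
$$M(\beta)=\tfrac12\tilde\omega^2(\mathbf k+\beta)^2-\psi''(\varrho).$$
The monodromy matrix of the oscillator is a nontrivial Jordan block. So in the strip $|\operatorname{Re}\beta|\le\frac12$, the inverse $M(\beta)^{-1}$ is uniformly bounded on even harmonics. On odd harmonics it is bounded away from $\beta=0$, where the kernel is spanned by $\varrho'$.

It remains to consider odd harmonics and small $\beta$. There (5.4) is analytic in $\beta$, and a Lyapunov-Schmidt reduction turns it into a scalar function. This function is even, by reversibility, and it vanishes at $0$, because of $b_1$. It is close to the corresponding function for $M$, whose zero has order two. By Rouché's theorem it has no other zero, and the kernel at $0$ is one-dimensional. ∎

**Proof of Theorem 1.3.** Approximate $(\phi_*''-1)/r^2$ in $C^1[-3,3]$ by an even polynomial $P$ with $P(0)<0$. Set $\phi''=1+r^2P+(r/2)^{2m}$. For large $m$, the polynomial $\phi$ is soft, strictly convex, and close to $\phi_*$ in $C^3[-\frac74,\frac74]$.

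Given a soft potential $\phi_0$, take instead $\phi=\phi_*+\chi(r/\epsilon)(\phi_0-\frac12r^2)$, with a cutoff function $\chi$ and small $\epsilon$. In both cases Proposition 5.1 applies. ∎

## 6. Multi-breathers

### 6.1. Construction

Let $\varsigma=\varsigma(\omega)\in(-1,0)$. By (5.1) and (5.2), a reversible breather satisfies
$$r_j=\beta_\pm\varsigma^{|j|}\cos\theta+o(|\varsigma|^{|j|}),\qquad\partial_\omega r_j=O(\langle j\rangle|\varsigma|^{|j|}),\qquad j\to\pm\infty.\tag{6.1}$$
Here $\beta_\pm$ is a nonzero multiple of the first harmonic of $\sum\varsigma^{\mp j}g(r_j)$. Let $\ell(\omega)$ be the time average of the total elongation $\sum r_j$.

**Lemma 6.1.** *Some soft, strictly convex polynomial has a reversible, strictly stable, transparent breather with $E'>0$, $\ell'\ne0$ and $\beta_+\beta_-\ne0$.*

**Proof.** In Proposition 5.2 we have $\beta_\pm\ne0$ for large $\Lambda$, since $\psi'(\varrho)\cos\theta\ge0$. Replace $\psi$ by $\psi+\epsilon\psi_1$, with $\psi_1$ odd and zero on $[-1,1]$. As $\Lambda\to\infty$, the derivative $\partial_\epsilon\ell$ at $\epsilon=0$ tends to the mean of $\chi\psi_1'(\varrho)$, where $\chi=M(0)^{-1}1$.

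The function $\chi$ is even and $\pi$-periodic, and it vanishes on no interval. By placing the support of $\psi_1'$ between the two extreme amplitudes, we can make this mean zero at $\omega_1$ and nonzero at $\omega_2$. So for large $\Lambda$ and then small $\epsilon\neq0$, the function $\ell$ is not constant. Choose $\omega$ with $\ell'(\omega)\ne0$, approximate by a polynomial as before, and apply Proposition 5.1. ∎

Fix this breather $b$ and an integer $N\ge2$. Let $j_1=0$ and $j_{m+1}-j_m=d+k_m$, where the $k_m$ are fixed and $d\to\infty$. Set $\epsilon=|\varsigma|^d$. Let $b^m$ be $b$, translated to the bond $j_m$ and shifted in phase by $\theta_m\in\{0,\pi\}$. We choose the phases so that
$$\kappa_m:=\frac{\beta_+\beta_-(\varsigma^{-1}-\varsigma)}{2\omega}\,\varsigma^{d+k_m}\cos(\theta_{m+1}-\theta_m)>0.$$
With $\kappa_0=\kappa_N=0$, define a matrix $\mathcal A$, independent of $d$, by
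$$\epsilon(\mathcal Ac)_m=\kappa_m(c_{m+1}-c_m)-\kappa_{m-1}(c_m-c_{m-1}).$$
It is negative definite on $\{\sum c_m=0\}$. As all $k_{m+1}-k_m\to\infty$, its nonconstant eigenvectors tend to multiples of $(1,\dots,1,-l,0,\dots,0)$, with $l$ entries $1$. So we can fix the $k_m$ such that
$$\textstyle\sum_mm\,c_m\ne0\quad\text{for every eigenvector }c\text{ of }\mathcal A.\tag{6.2}$$

We solve (5.1) in the supremum norm with weight $\exp\bigl(\kappa\operatorname{dist}(j,\{j_m\})\bigr)$, for a small fixed $\kappa>0$. Since $g(r)=O(r^3)$, the sum $\sum r^m$ is a solution up to $O(\epsilon)$. The derivative of the equation has the approximate inverse
$$1+\sum_m\bigl[(1-\mathcal G_\omega g'(r^m))^{-1}-1\bigr],$$
with an error that tends to zero. So for large $d$ there is a reversible breather $\mathbf b=\sum b^m+O(\epsilon)$. It belongs to a smooth family whose energy has derivative $NE'+o(1)>0$. Write $\mathbf a=\nabla^2H(\mathbf b)$.

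### 6.2. Proof of Theorem 1.4

We show that $\mathbf b$ satisfies (S) for large $d$. Otherwise there is a sequence $d\to\infty$ with Floquet solutions $e^{zt}Y$ that violate (S). The exponents are bounded, so we may assume that $z\to z_*$. We pass to further subsequences without mention.

If $\operatorname{Re}z>0$, let $Q^k$ be the velocity part of $Y^k$, divided by $z+ik\omega$. This is the displacement. Pairing its second order equation with $Q$ and taking the imaginary part gives the Krein identity
$$\sum_k(\operatorname{Im}z+k\omega)\|Q^k\|^2=0.\tag{6.3}$$

*The case $z_*\ne0$.* Let $\alpha_m=\sup_ne^{-\kappa|n-2j_m|}|Y_n|$, with $\kappa$ decreased if necessary, and normalize $\max\alpha_m=1$. The source $F=L(\mathbf a-1)Y$ satisfies $|F_n|\le C\sum\alpha_me^{-\kappa|n-2j_m|}$. Center $Y$ at a bump with $\alpha_m=1$. By (3.4), it converges to a nonzero Floquet solution for $b$. Its nonzero harmonics stay bounded in $\ell^2$. So we contradict (S) for $b$ if $Y^0$ stays bounded in $\ell^2$, or if $z_*=\pm2i$ and $Y^0$ stays bounded in $\ell^\infty$.

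The first alternative holds if $z_*\notin[-2i,2i]$. By (6.3), it also holds if $z_*\in[-2i,2i]$ and $\operatorname{Re}z>0$. The second holds if $z$ is imaginary, $|z|\ge2$, and $z_*=\pm2i$. Indeed, $x_j=(-1)^jY_{2j+1}^0$ is then $O(1)$ at the bumps, and $(\Delta+4-|z|^2)x$ decays exponentially away from them. So the maximum principle bounds $x$.

There remains the case of square-summable $Y$ with $z\in[-2i,2i]$. Let $m$ be the first index with $\alpha_m\ge d^{-2(N-m)}$, and center $Y/\alpha_m$ at this bump. In (5.3) and (3.3), the earlier bumps contribute $O(1/d)$ near the center, and the later ones contribute exponentially little. So the limit is nonzero and decays at $-\infty$. This contradicts transparency.

*The case $z_*=0$.* We first prove an estimate. Let $U$ be square-summable and orthogonal, in $L^2(d\theta;\ell^2)$, to all $\partial_\theta b^m$ and $\partial_\omega b^m$. Suppose that
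$$(z+\omega\partial_\theta-L\mathbf a)U=\sum_m\bigl(x_m\partial_\theta b^m+y_m\partial_\omega b^m\bigr)+G.$$
Then, for small $z$ and large $d$,
$$\sup_n|U_n|+|x|+|y|\le C\sum_n|G_n|.\tag{6.4}$$
If not, normalize the left side to $1$ and take limits at each bump. Pairing the limit equation with $\nabla H(b)$ shows that $y\to0$. For small $z$, the outgoing inverse of $z-L$ is bounded from $\ell^1$ to $\ell^\infty$, and $(z-L)^{-1}L=-1+O(z)$. Since $\omega\partial_\theta b=L\nabla H(b)$, it follows that $U$ is exponentially localized at the bumps, up to $o(1)$. So each limit is square-summable. By (S), it is a combination of $\partial_\theta b$ and $\partial_\omega b$. Orthogonality gives $U\to0$, and then $x\to0$. This contradiction proves (6.4).

Now decompose
$$Y-\gamma\,\partial_\theta\mathbf b=\sum_m\bigl(c_m\partial_\theta b^m+e_m\partial_\omega b^m\bigr)+U,\qquad\sum_mc_m=0,\tag{6.5}$$
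with $U$ orthogonal as above. By (6.4), we can normalize $|c|+|e|+|z\gamma|=1$. Using (6.1) and $(\omega\partial_\theta-La)\partial_\omega b=-\partial_\theta b$, we get from (6.4) that
$$U,\qquad e_m-z(c_m+\gamma),\qquad ze_m\qquad\text{are }O(d\epsilon).\tag{6.6}$$
If $z\ne0$, then the conserved quantity $\langle\nabla H(\mathbf b),e^{zt}Y\rangle$ vanishes, so $\sum e_m=O(d^2\epsilon)$. In all cases, therefore, $z\gamma=O(d^2\epsilon)$, $|c|\to1$, and $z^2=O(d^2\epsilon)$.

Next we use the energy balance. With $f=\nabla H(w)$, the energy on the sites $n_-<n\le n_+$ has the derivative $f_{n_+}f_{n_++1}-f_{n_-}f_{n_-+1}$. We take $n_\pm$ even and midway between adjacent bumps, or infinite at the two ends. Linearize this identity at $\mathbf b$, insert (6.5), and average over $\theta$. The term with $\gamma$ drops out. The left side becomes $E'z^2c_m+o(\epsilon)$. By (6.1), the flux term between the bumps $m$ and $m+1$ becomes $\kappa_m(c_{m+1}-c_m)+o(\epsilon)$. Thus
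$$E'z^2c=\epsilon\mathcal Ac+o(\epsilon).$$
It follows that $c$ tends to a nonconstant eigenvector of $\mathcal A$, and that $z\epsilon^{-1/2}$ has a nonzero imaginary limit. Then $\gamma\to0$, and we absorb $\gamma$ into $c$.

Suppose that $\operatorname{Re}z>0$. Let $q^m$ be the oscillating part of the displacement of $b^m$. By (6.6) and (3.3), the nonzero harmonics of $Q$ are those of $\sum c_m(\partial_\theta q^m+z\partial_\omega q^m)$, up to $o(|z|)$ in $\ell^2$. Their contribution to (6.3) is
$$\operatorname{Im}z\;|c|^2\,\frac d{d\omega}\Bigl(\omega\,\overline{\|\partial_\theta q\|^2}\Bigr)+o(|z|)=\operatorname{Im}z\,\Bigl(\frac{E'}\omega+o(1)\Bigr).$$
Here the bar denotes the mean over $\theta$, and we have used that the derivative of the energy with respect to the action is $\omega$. The term $k=0$ cannot have the opposite sign. This contradicts (6.3).

So $z$ is imaginary. Let $R$ be the zeroth harmonic of the strain part of $Y$, and let $\tilde F$ be that of $(\mathbf a-1)Y$. Both decay exponentially, and $(z^2-\Delta)R=\Delta\tilde F$. Pairing with $\sin(\xi j)$, where $2\sin(\xi/2)=|z|$, gives $\sum\tilde F_j\sin(\xi j)=0$. The mean stress vanishes along the family $b$. So (6.6) implies
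$$\tilde F_j=-z\sum_mc_m\,\partial_\omega\overline{r^m_j}+O\bigl(d\epsilon\,e^{-\kappa\operatorname{dist}(j,\{j_m\})}\bigr).$$
Dividing the sum by $z\xi d$ and letting $d\to\infty$, we obtain $\ell'\sum m\,c_m=0$. This contradicts (6.2) and Lemma 6.1.

Thus $\mathbf b$ is strictly stable for all large $d$, and Theorem 1.2 applies to it. ∎
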